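# Finite-dimensional modules over quantum affine symmetric pairs via twisted Yangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the finite-dimensional modules over a shifted quantum affine symmetric pair of split simply-laced type with modules over a tensor product of two shifted twisted Yangians, for any $q$ which is not a root of unity. As an application, we classify the finite-dimensional simple modules in type $\mathsf{AI}$, up to changes of sign, in every rank greater than one.

## 1. Introduction

Drinfeld [Dri88] and Chari and Pressley [CP95] classified the finite-dimensional simple modules over Yangians and quantum affine algebras by tuples of polynomials. Gautam and Toledano Laredo [GTL13, GTL16] later explained the resemblance between the two answers by an equivalence of categories.

For symmetric pairs, much less is known. Molev classified the simple modules over orthogonal and symplectic twisted Yangians [Mol07]. For the twisted $q$-Yangians of [MRS03], the symplectic case was settled by Gow and Molev [GM10]. The orthogonal case, or type $\mathsf{AI}$, lacks an evident highest weight theory. In rank one, where the algebra is the $q$-Onsager algebra, the classification is due to Ito and Terwilliger [IT10] (see also [Prz25]). To our knowledge, it has remained open in all higher ranks.

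Several new tools have recently become available. They include Drinfeld presentations [LW21, LWZ23], boundary $q$-characters [Prz25, LP25] and a Drinfeld comodule structure [ALPV26]. Twisted Yangians are also known to be degenerations of quantum affine symmetric pairs [LWZ25], but a degeneration does not identify module categories.

In this paper we construct an equivalence of categories and use it to solve the classification problem in type $\mathsf{AI}$. The method comes from the GKLO representations of Li and Przeździecki [LP26] (see also [GKLO05, BPT25, LWW25, LWW26]). There, each current is a sum of delta functions at points paired by a reflection, plus a term at a fixed point, and the relations are checked residue by residue. We show that every finite-dimensional module has such a description. The trigonometric factors can then be exchanged for rational ones at each point.

Two features have no untwisted analogue. First, the reflection $z\mapsto z^{-1}$ has two fixed points, so two twisted Yangians appear. Second, these may carry opposite nonzero shifts even when the original algebra is unshifted. This produces additional families of simple modules.

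## 2. Shifted quantum affine symmetric pairs and twisted Yangians

Let $\Gamma$ be a finite graph without loops or multiple edges, with vertex set $I$ and Cartan matrix $(a_{ij})$. We write $i\sim j$ if $a_{ij}=-1$, and abbreviate $a=a_{ij}/2$. Fix $q\in\mathbb C^\times$, not a root of unity, and a value of $\log q$. Set
$$[x]=\frac{q^x-q^{-x}}{q-q^{-1}},\qquad [x,y]_t=xy-tyx,\qquad \delta(z)=\sum_{r\in\mathbb Z}z^r .$$

**Definition 2.1** ([LP26]). For $\mu\in\mathbb Z^I$, the algebra $\mathbf U_\mu$ is generated by the coefficients of $A_i(z)=\sum_{r\in\mathbb Z}A_{i,r}z^r$ and $\Theta_i(z)=z^{-\mu_i}(1+\sum_{r>0}\Theta_{i,r}z^r)$. The $\Theta_i$ commute, $A_i$ commutes with $A_j$ if $a_{ij}=0$, and
$$\Theta_i(z)A_j(w)=\frac{(1-q^{-a_{ij}}z/w)(1-q^{a_{ij}}zw)}{(1-q^{a_{ij}}z/w)(1-q^{-a_{ij}}zw)}A_j(w)\Theta_i(z),\tag{2.1}$$
$$\operatorname{Sym}_{z,w}(q^2z-w)A_i(z)A_i(w)=\frac{q^{-2}\delta(zw)}{q-q^{-1}}\operatorname{Sym}_{z,w}(q^2z-w)\Theta_i(w).\tag{2.2}$$
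For $i\sim j$, we also impose
$$(q^{-1}z-w)A_i(z)A_j(w)=(z-q^{-1}w)A_j(w)A_i(z),\tag{2.3}$$
$$\begin{aligned}&\operatorname{Sym}_{w_1,w_2}\big(A_i(w_1)A_i(w_2)A_j(z)-[2]A_i(w_1)A_j(z)A_i(w_2)+A_j(z)A_i(w_1)A_i(w_2)\big)\\&=-\frac{\delta(w_1w_2)}{q-q^{-1}}\operatorname{Sym}_{w_1,w_2}\frac{[2]\frac z{w_1}[\Theta_i(w_2),A_j(z)]_{q^{-2}}+(1+\frac{w_2}{w_1})[A_j(z),\Theta_i(w_2)]_{q^{-2}}}{1-q^2w_2/w_1}.\end{aligned}\tag{2.4}$$

We have set the central generators of [LP26] equal to $1$. On a simple module, this can always be achieved by rescaling. For $\Gamma$ of finite type, $\mathbf U_0$ is the split quantum affine symmetric pair algebra [LW21], and the case $\Gamma=\mathsf A_{N-1}$ is type $\mathsf{AI}$. Put $\acute\Theta_i(z)=\frac{1-q^{-2}z^2}{1-z^2}\Theta_i(z)$.

We will treat two cases in parallel:

- the *rational* case, where $s(x)=x$ and $E=\mathbb C$;
- the *trigonometric* case, where $s(x)=[x]$ and $E=\mathbb C/\tau\mathbb Z$, with $\tau=\pi\sqrt{-1}/\log q$.

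In both cases $s(u-v)s(u+v)=s(u)^2-s(v)^2$. Set
$$r_{ij}(x)=\frac{s(x+a)}{s(x-a)},\qquad g_{ij}(u,v)=\frac{r_{ij}(u-v)}{r_{ij}(u+v)}=\frac{s(u)^2-s(v-a)^2}{s(u)^2-s(v+a)^2}.$$

A *test function* on $E^k$ is an arbitrary choice of a holomorphic germ at each point. A *distribution* is a linear map on test functions which depends on finitely many Taylor coefficients at finitely many points. The symbol $\oint$ denotes the sum of all residues on $E$.

**Definition 2.2.** An *$s$-module of shift $\mu$* is a finite-dimensional space $V$ with $\operatorname{End}V$-valued distributions $B_i$ and commuting $\operatorname{End}V$-valued functions $\psi_i(u)$. Each $\psi_i$ is rational in $s(u)^2$, with leading term $s(u)^{2\mu_i}$. We require that $B_i$ and $B_j$ commute if $a_{ij}=0$, and that
$$\psi_i(u)B_j(v)=g_{ij}(u,v)B_j(v)\psi_i(u),\tag{H}$$
$$\big\langle s(u-v-a)B_i(u)B_j(v)-s(u-v+a)B_j(v)B_i(u),F\big\rangle=-\delta_{ij}\oint F(-v,v)s(2v)\psi_i(v)\,dv.\tag{Q}$$
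For $i\sim j$ and $F$ symmetric in $u_1,u_2$, we further require
$$\big\langle B_i(u_1)B_i(u_2)B_j(v)-s(2)B_i(u_1)B_j(v)B_i(u_2)+B_j(v)B_i(u_1)B_i(u_2),F\big\rangle=-R(F),\tag{S}$$
where
$$R(F)=\frac12\oint\Big\langle B_j(v),\frac{F(-u,u,v)}{s(u-v+\frac12)s(u+v-\frac12)}\Big\rangle s(2u)\psi_i(u)\,du .$$
In the trigonometric case $s$ is antiperiodic, so $F$ in (Q) is taken antiperiodic in each variable.

**Definition 2.3.** The algebra $\mathbf Y_\mu$ is generated by $b_{i,r}=\langle B_i,u^r\rangle$ $(r\ge0)$ and the coefficients of commuting even series $\psi_i(u)=\sum_rh_{i,r}u^{-r-1}=u^{2\mu_i}+\cdots$. The relations are those of Definition 2.2 for $s(x)=x$ and polynomial test functions. Here all functions of $u$ are expanded at infinity, and $\oint$ is the formal residue.

This is the shifted twisted Yangian with shift $2\mu$ (cf. [BPT25, LWW25]). For instance, (Q) reads
$$[b_{i,r+1},b_{j,t}]-[b_{i,r},b_{j,t+1}]=a\{b_{i,r},b_{j,t}\}-2\delta_{ij}(-1)^rh_{i,r+t+1}.\tag{2.5}$$
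For $\mu=0$ we recover the presentation of [LWZ23]. The Serre relation there is
$$\operatorname{Sym}_{k,l}[b_{i,k},[b_{i,l},b_{j,r}]]=(-1)^k\sum_{p\ge0}4^{-p}\big([h_{i,k+l-2p-1},b_{j,r+1}]-\{h_{i,k+l-2p-1},b_{j,r}\}\big).$$
It agrees with (S) by (H) and the identity $(v-1)g_{ij}-(v+1)=-2(u^2-\frac14)/(u^2-(v-\frac12)^2)$.

## 3. Finite-dimensional modules

From now on, all modules are finite-dimensional unless stated otherwise. By Lemma 4.1 below, $\mathbf U_\mu$-modules and $\mathbf Y_\mu$-modules are the same as trigonometric and rational $s$-modules, respectively.

### 3.1. Supports

A *weight* of an $s$-module is a joint eigenvalue $\xi=(\xi_i(u))_{i\in I}$ of the $\psi_i$. Define even distributions $D_i$ by
$$\langle D_i,f\rangle=\oint f(u)\,\psi_i(u)^{-1}\,d\psi_i(u).$$
A *mode* is a point $(i,u)\in I\times E$. It is *fixed* if $u=-u$. A set $X$ of modes is *saturated* if it is stable under $(j,v)\mapsto(j,-v)$ and under $(j,v)\mapsto(i,v\pm a)$ whenever $a_{ij}\ne0$. A module is *supported on $X$* if all the $B_i$ and $D_i$ are. When $X=I\times\Sigma$, we say that it is supported on $\Sigma$.

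The group generated by $u\mapsto-u$ and $u\mapsto u+\frac12$ acts freely on $\mathbb C/\tau\mathbb Z$ away from $\frac14\mathbb Z$ and $\frac\tau2+\frac14\mathbb Z$. Lifting each free orbit, we obtain a set $\Omega\subset\mathbb C$ which is stable under this group, contains $\frac14\mathbb Z$, and maps bijectively onto the complement of $\frac\tau2+\frac14\mathbb Z$. We fix such an $\Omega$.

### 3.2. The equivalence

Our first theorem is the analogue of [GTL16] for symmetric pairs.

**Theorem 3.1.** *The category of $\mathbf U_\mu$-modules is equivalent to the direct sum, over $\mu^++\mu^-=\mu$, of the categories of $\mathbf Y_{\mu^+}\otimes\mathbf Y_{\mu^-}$-modules which are supported on $\Omega$ for the first factor and on $\frac14\mathbb Z$ for the second.*

*The equivalence preserves underlying vector spaces. The eigenvalues of $\acute\Theta_i(z)$ are obtained from the products $\xi_i^+\xi_i^-$ by replacing each factor $u^2-p^2$ of $\xi_i^\pm$ with $z+z^{-1}\mp(q^{2p}+q^{-2p})$.*

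Thus a simple $\mathbf U_0$-module corresponds to a product $V_+\otimes V_-$ of simple modules with opposite shifts. We call it *straight* if these shifts vanish, and *crossed* otherwise. A *change of sign* is a twist of $V_+$ or $V_-$ by an automorphism $b_{i,r}\mapsto\epsilon_ib_{i,r}$ with $\epsilon\in\{\pm1\}^I$. Let $\operatorname{Irr}(\Sigma)$ be the set of isomorphism classes of simple $\mathbf Y_0$-modules supported on $\Sigma$.

**Theorem 3.2.** *Let $\Gamma$ be connected and bipartite, with at least two vertices.*

1. *For every simple $\mathbf Y_0$-module $L$, there is $\theta(L)\in\{0,1\}$ such that each component of each weight of $L$ has total order $-2\theta(L)$ on $\mathbb Z$ and $2\theta(L)$ on $\frac12+\mathbb Z$.*
2. *Straight simple $\mathbf U_0$-modules are in bijection with pairs $(L_+,L_-)\in\operatorname{Irr}(\Omega)\times\operatorname{Irr}(\frac14\mathbb Z)$.*
3. *Up to changes of sign on both sides, crossed simple $\mathbf U_0$-modules are in bijection with those pairs for which $\theta(L_+)\ne\theta(L_-)$.*

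### 3.3. Type $\mathsf{AI}$

Let $\Gamma=\mathsf A_{N-1}$ with $N\ge3$, and $n=\lfloor N/2\rfloor$. By [LWZ23], $\mathbf Y_0$ is the special subalgebra of the twisted Yangian $Y(\mathfrak o_N)$.

We recall Molev's classification [Mol07, §§4.2, 4.4, 4.5]. A simple $Y(\mathfrak o_N)$-module is determined by its highest weight, which consists of series $\nu_1(u),\dots,\nu_n(u)$ and, for odd $N$, an even series $\nu_0(u)$. The finite-dimensional ones are those with
$$\frac{\nu_{k-1}(u)}{\nu_k(u)}=\frac{P_k(u+1)}{P_k(u)}\qquad(2\le k\le n)$$
and, for odd and even $N$ respectively,
$$\frac{\nu_0(u)}{\nu_1(u)}=\Big(\frac{2u+1}{2u}\Big)^{\theta}\frac{P_1(u+1)}{P_1(u)},\qquad \frac{\nu_1(-u)}{\nu_1(u)}=\Big(\frac{2u+1}{2u-1}\Big)^{\theta}\frac{P_1(u+1)}{P_1(u)}.\tag{3.1}$$
Here $\theta\in\{0,1\}$ and the $P_k$ are monic polynomials. For even $N$, one requires $P_1(u)=P_1(1-u)$ and also includes the conjugates of these modules by a reflection in $O_N$, which is a change of sign. Let $L(P,\theta)$ denote the resulting simple $\mathbf Y_0$-module.

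Let $\mathcal P$ be the set of $n$-tuples $\mathbf P$ of polynomials with constant term $1$. For even $N$, we require $\mathbf P_1$ to be a product of factors $(1-cz)(1-q^2c^{-1}z)$. There are unique monic $P_k^+$ and $P_k^-$, with roots in $\Omega$ and $\frac14\mathbb Z$ respectively, such that
$$\mathbf P_k(z)=\prod_{P_k^+(p)=0}(1-q^{2p}z)\prod_{P_k^-(p)=0}(1+q^{2p}z).$$

We can now state the classification.

**Theorem 3.3.** *For $\mathbf P\in\mathcal P$ and $\theta_\pm\in\{0,1\}$, the pair $L_\pm=L(P^\pm,\theta_\pm)$ defines a straight simple $\mathbf U_0$-module $V(\mathbf P;\theta_+,\theta_-)$. If $\theta_+\neq\theta_-$, it also defines a crossed one, $V^\times(\mathbf P;\theta_+,\theta_-)$. Up to changes of sign, every simple $\mathbf U_0$-module belongs to one of these six families.*

*Two members agree up to changes of sign if and only if they lie in the same family and their modules $L_\pm$ agree up to changes of sign. For odd $N$, this happens only when their labels are equal.*

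Theorem 3.1 is proved in §4, and Theorems 3.2 and 3.3 in §5.

**Remark 3.4.** The crossed modules are affine counterparts of the non-classical representations of $U'_q(\mathfrak{so}_N)$ classified in [IK05]. Each of our labels accounts for at most $4^{N-1}$ isomorphism classes. We do not compute the exact number for crossed labels.

**Remark 3.5.** In types $\mathsf D$ and $\mathsf E$, Theorem 3.2 reduces the classification to the unshifted twisted Yangian. We do not solve that problem here.

**Remark 3.6.** Multiplying currents by square roots of Cartan series is a device from [GTL13]. Proposition 4.6 below is in the spirit of Drinfeld tensor products, whose analogue for symmetric pairs appears in [ALPV26].

## 4. Proof: part I

We first rewrite the relations in terms of residues. We then show how to change the function $s$, and how to separate a module along a partition of its support.

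### 4.1. Auxiliary results

**Lemma 4.1.** *$\mathbf U_\mu$-modules (resp. $\mathbf Y_\mu$-modules) are the same as trigonometric (resp. rational) $s$-modules of shift $\mu$.*

*Proof.* By (2.1), $[\Theta_{i,1},A_i(w)]$ is a nonzero multiple of $(w^{-1}-w)A_i(w)$. Since $\operatorname{ad}\Theta_{i,1}$ satisfies a polynomial equation on $\operatorname{End}V$, the series $A_i(w)$ is killed by a nonzero polynomial. The RHS of (2.2) equals
$$(q-q^{-1})^{-1}\delta(zw)(z^{-1}-z)\big(\acute\Theta_i(z)-\acute\Theta_i(z^{-1})\big),$$
so it too is killed by a polynomial in $z$. Hence $\acute\Theta_i(z)$ and $\acute\Theta_i(z^{-1})$ are expansions of the same rational function (cf. [Prz25]).

Put $z=q^{-2u}$ and
$$\psi_i(u)=\frac{\acute\Theta_i(z)}{(q-q^{-1})^{2\mu_i}},\qquad\langle B_i,q^{2ru}\rangle=c_iA_{i,r},\qquad c_i^2=\frac{q^2-1}{2(q-q^{-1})^{2\mu_i}\log q}.$$
For a rational function $f(z)$, the constant term at $0$ minus the constant term at $\infty$ is $2\log q\oint f\,du$. Therefore (2.1)–(2.3) become (H) and (Q).

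In (2.4), put $w=w_2=w_1^{-1}$ and move $\Theta_i$ to the right by (2.1). The fraction under $\operatorname{Sym}$ becomes
$$\frac{(1-q^{-2})(1-w^2)}{(1-q^{-1}w/z)(1-qwz)}A_j(z)\acute\Theta_i(w).$$
This is odd under $w\mapsto w^{-1}$, so its symmetrization is again a difference of two expansions. We obtain (S). Laurent polynomials realize any finite collection of Taylor coefficients, so the relations hold for all test functions. Every step is reversible.

In the rational case, the subleading coefficient $h$ of $\psi_i$ satisfies $[h,b_{i,r}]=4b_{i,r+1}$, so $B_i$ is a distribution. Then (Q) shows that $\psi_i$ is rational. ∎

**Lemma 4.2.** *In any $s$-module,*
$$\psi_i(u)=\Pi_s(D_i):=\exp\big\langle D_i(w),\tfrac12\log(s(u)^2-s(w)^2)\big\rangle\tag{4.1}$$
*for any branch of the logarithm which is even in $w$. Moreover,*
$$[\langle D_i,f\rangle,B_j(v)]=\big(f(v-a)+f(a-v)-f(v+a)-f(-v-a)\big)B_j(v).\tag{4.2}$$

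*Proof.* On the generalized weight space of $\xi$, write $\psi_i=\xi_i\exp\omega_i$. Here $\omega_i$ is nilpotent, rational in $s(u)^2$, and zero at infinity. Then
$$\langle D_i,f\rangle=\sum_p\operatorname{ord}_p(\xi_i)f(p)-\oint\omega_i\,df .$$
In (4.1), the first term gives $\xi_i$, since the orders at fixed points are even. The second gives the partial fraction expansion of $\omega_i$.

Differentiating (H) yields $[\psi_i^{-1}\partial_u\psi_i,B_j(v)]=\partial_u\log g_{ij}(u,v)\,B_j(v)$. Taking residues against $f$ proves (4.2). ∎

The proof shows that $\Pi_s$ may be applied to the restriction of $D_i$ to any symmetric set, and with either choice of $s$. The result is always a monic rational function of $s(u)^2$.

We will often use the following observation. Let $Z_i$ be test functions whose values commute with each other and with all $B_j,\psi_j$. Absorbing them into $F$ shows that
$$\text{(Q) and (S) are preserved by }\quad B_i(u)\mapsto Z_i(u)B_i(u),\quad\psi_i(u)\mapsto Z_i(u)Z_i(-u)\psi_i(u).\tag{4.3}$$
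In particular, a module can be twisted by any even function $\chi$ from modes to $\{\pm1\}$.

For a mode $y=(j,v)$, let $B(y)$ be the part of $B_j$ concentrated at $v$. Let $\alpha_y$ be the divisor of $(g_{ij}(\cdot,v))_{i\in I}$ on $I\times E$. By (4.2), $B(y)$ shifts the divisors of weights by $\alpha_y$. Note that $\alpha_{-y}=-\alpha_y$, so $\alpha_y=0$ for fixed $y$.

**Lemma 4.3.** *For every even sign function $\chi$, there is a homomorphism $\eta$ from divisors to $\{\pm1\}$ with $\eta(\alpha_y)=\chi(y)$ for all non-fixed $y$. Consequently, the twist by $\chi$ depends, up to isomorphism, only on the values of $\chi$ at fixed modes.*

*Proof.* We show that the $\alpha_y$, for non-fixed $y$ taken up to sign, are independent modulo $2$. A nonempty sum of them is congruent to
$$\sum_{(j,v)\in T}\ \sum_{i:\,a_{ij}\ne0}\big((i,v-a)+(i,v+a)\big)$$
for a nonempty finite set $T$. As $\frac12$ has infinite order in $E$, we can choose $(j,v)\in T$ such that no $(j',v+\frac k2)$ with $k>0$ lies in $T$. Then $(j,v+1)$ occurs exactly once in the sum.

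For the last claim, let $\eta$ act on each generalized weight space by its value on the divisor of the weight. This operator is the required intertwiner. ∎

Next, we put the Serre relation into a form which is stable under rescaling the currents. Fix $i\sim j$ and write $s_k^\pm=s(u_k-v\pm\frac12)$. Expanding the products gives
$$s_1^-s_2^--s(2)s_1^-s_2^++s_1^+s_2^+=-s(u_1-u_2-1).\tag{4.4}$$

**Lemma 4.4.** *Suppose that test functions $F_1,F_2,F_3,M$ satisfy*
$$s_1^-s_2^-F_1+s_1^-s_2^+F_2+s_1^+s_2^+F_3=s(u_1-u_2-1)M,$$
*with $M$ symmetric in $u_1,u_2$. Then, in any $s$-module,*
$$\langle B_i(u_1)B_i(u_2)B_j(v),F_1\rangle+\langle B_i(u_1)B_j(v)B_i(u_2),F_2\rangle+\langle B_j(v)B_i(u_1)B_i(u_2),F_3\rangle=R(M).$$

*Proof.* By (4.4) and (S), the claim holds for the triple $(-M,s(2)M,-M)$. Subtracting it, we may assume $M=0$. The germs $s_1^\pm,s_2^\pm$ are pairwise coprime, so $F_1=s_2^+K$ and $F_3=s_1^-K'$ for some test functions $K,K'$. Hence
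$$(F_1,F_2,F_3)=K\,(s_2^+,-s_2^-,0)+K'\,(0,-s_1^+,s_1^-).$$
Both summands contribute zero, by (Q) for the pair $i,j$. ∎

### 4.2. Changing the function $s$

**Proposition 4.5.** *Let $\Sigma\subset\mathbb C$ be stable under $u\mapsto-u$ and $u\mapsto u+\frac12$, and suppose that it injects into $\mathbb C/\tau\mathbb Z$. Then the categories of rational and trigonometric modules supported on $\Sigma$ are isomorphic. The isomorphism preserves $V$ and the $D_i$.*

*Proof.* Let $s$ be one of the two functions and $\tilde s$ the other. The even function $\rho=\tilde s/s$ is a unit at every point of $\Sigma+\Sigma=\Sigma-\Sigma$. Choose an even family of germs $\lambda=\log\rho$ there, and set
$$\varphi_{ij}(u,v)=\exp\tfrac12\big(\lambda(u-v+a)+\lambda(u+v-a)-\lambda(u-v-a)-\lambda(u+v+a)\big),$$
$$m_{ij}(u,v)=\rho(u-v-a)\varphi_{ij}(u,v)=\rho(u-v+a)\varphi_{ji}(v,u).$$
The last equality holds because $\lambda$ is even. Thus $m_{ij}$ is symmetric. Also $\varphi_{ji}(v,u)\varphi_{ji}(v,-u)=1$.

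Given an $s$-module supported on $\Sigma$, define even families of germs on $\Sigma$ by
$$H_i(u)=\langle D_i(w),\lambda(u-w)\rangle,$$
$$G_i(u)=\exp\big(\tfrac12H_i(u)+\tfrac12\lambda(2u)-\tfrac14\lambda(2u+1)-\tfrac14\lambda(2u-1)\big).$$
Put
$$\tilde B_i(u)=B_i(u)G_i(u),\qquad\tilde\psi_i=\Pi_{\tilde s}(D_i).$$
Near $\Sigma$ we have $\tilde\psi_i=\psi_i\exp H_i$, and therefore
$$m_{ii}(-u,u)\,G_i(u)^2\,s(2u)\psi_i(u)=\tilde s(2u)\tilde\psi_i(u).\tag{4.5}$$
By (4.2),
$$G_i(u)B_j(v)=\varphi_{ij}(u,v)B_j(v)G_i(u).\tag{4.6}$$
We check the relations for $\tilde s$. The $G_i$ commute with each other and with the $\psi_j$, so they can be absorbed into test functions once they stand on the right.

*Relation* (H). This follows from $g_{ij}\varphi_{ij}^2=\tilde g_{ij}$ and analytic continuation in $u$. Commutativity for $a_{ij}=0$ is clear, since then $\varphi_{ij}=1$.

*Relation* (Q). By (4.6), its LHS for $\tilde B$ and $F$ equals its LHS for $B$ and $Fm_{ij}(u,v)G_i(u)G_j(v)$. The two right-hand sides agree by (4.5).

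*Relation* (S). Write $\rho_k^\pm=\rho(u_k-v\pm\frac12)$ and
$$W=F\,m_{ij}(u_1,v)\,m_{ij}(u_2,v)\,G_i(u_1)G_i(u_2)G_j(v).$$
By (4.6), the LHS of (S) for $\tilde B$ is the expression in Lemma 4.4 with
$$(F_1,F_2,F_3)=\varphi_{ii}(u_1,u_2)\,W\Big(\frac1{\rho_1^+\rho_2^+},\ \frac{-\tilde s(2)}{\rho_1^+\rho_2^-},\ \frac1{\rho_1^-\rho_2^-}\Big).$$
Identity (4.4) for $\tilde s$ shows that the hypothesis of that lemma holds for the symmetric function
$$M=-\frac{m_{ii}(u_1,u_2)\,W}{\rho_1^+\rho_1^-\rho_2^+\rho_2^-}.$$
Now set $(u_1,u_2)=(-u,u)$. Then
$$\frac{m_{ij}(u_1,v)m_{ij}(u_2,v)}{\rho_1^-\rho_2^-}=\varphi_{ji}(v,-u)\varphi_{ji}(v,u)=1.$$
The factor $\rho_1^+\rho_2^+$ changes $s$ to $\tilde s$ in the denominator of $R$. Together with (4.5), this gives $R(M)=-\tilde R(F)$, as required.

The construction commutes with homomorphisms, and replacing $\lambda$ by $-\lambda$ inverts it. ∎

### 4.3. Separating the support

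Let $I\times E=X'\sqcup X''$ with both parts saturated. A *separated pair* is a space with two $s$-module structures $(B',\psi')$ and $(B'',\psi'')$, supported on $X'$ and $X''$. The two structures are required to commute, with one exception: $B'(i,u)$ and $B''(j,u)$ anticommute when $u$ is fixed and $i\sim j$.

**Proposition 4.6.** *The category of $s$-modules of shift $\mu$ is equivalent to the direct sum, over $\mu'+\mu''=\mu$, of the categories of separated pairs of shifts $\mu',\mu''$. The underlying space is preserved, and $\psi_i=\psi_i'\psi_i''$.*

*Proof.* Split $D_i=D_i'+D_i''$ according to support, and put $\psi_i'=\Pi_s(D_i')$ and $\psi''_i=\Pi_s(D''_i)$. By (4.2) and saturation, $D_i'$ commutes with $B(y)$ for $y\in X''$, and vice versa. The semisimple operators $\frac12\langle D_i',1\rangle$ are central, and their eigenvalues give the decomposition over $\mu'$.

For $x=(i,u)\in X'$, define
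$$G'_i(u)=\exp\big\langle D_i''(w),-\tfrac14\log(s(u)^2-s(w)^2)\big\rangle,\qquad B'(x)=B(x)G_i'(u).$$
The branches are chosen once and for all, even in both variables. Define $G''$ and $B''$ in the same way. Since $(G_i')^2=(\psi_i'')^{-1}$, observation (4.3) shows that the relations involving only modes in $X'$ hold if and only if $(B',\psi')$ is an $s$-module. The same applies to $X''$.

*Mixed quadratic relations.* Let $x=(i,u)\in X'$ and $y=(j,v)\in X''$. By saturation, $r_{ij}(u\pm v)$ are units, and the relation between these modes is
$$B(x)B(y)=r_{ij}(u-v)B(y)B(x).\tag{4.7}$$
By (4.2), we have $G_i'(u)B(y)=\varphi'B(y)G_i'(u)$ and $G''_j(v)B(x)=\varphi''B(x)G_j''(v)$ for scalar germs satisfying
$$\varphi'^2=\frac{r_{ij}(u+v)}{r_{ij}(u-v)},\qquad\varphi''^2=r_{ij}(u+v)\,r_{ij}(u-v).$$
The germ $\varphi'$ is even in $u$ and is inverted by $v\mapsto-v$. For $\varphi''$ the roles of $u$ and $v$ are exchanged. Thus (4.7) is equivalent to
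$$B'(x)B''(y)=\sigma(x,y)B''(y)B'(x),\qquad\sigma=r_{ij}(u-v)\varphi'/\varphi''.$$
These formulae show that $\sigma^2=1$, and that $\sigma$ is even in $x$ and in $y$.

If $x$ and $y$ are both fixed, then $\varphi'=\varphi''=1$ at $(u,v)$, so $\sigma=r_{ij}(u-v)$. This equals $-1$ if $u=v$ and $i\sim j$. It equals $1$ otherwise, because $r_{ij}(\tau/2)=1$.

The remaining signs can be removed. By Lemma 4.3, choose $\eta_x=\eta_{-x}$ with $\eta_x(\alpha_y)=\sigma(x,y)$ for non-fixed $y$. Multiply $B'(x)$ by $\eta_x$ evaluated on the weight of $\psi''$. Now $B'(x)$ commutes with $B''(y)$ for non-fixed $y$. For fixed $y$, modify $B''(y)$ in the same way, using the weight of $\psi'$. By (4.3), neither step disturbs the two module structures, and we obtain a separated pair.

All these operations are invertible. It remains to prove that the mixed instances of (S) follow from the other relations.

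*Mixed Serre relations.* Let $F$ be concentrated at the points $(u_1,u_2,v)$ and $(u_2,u_1,v)$, where the three modes do not all lie in one part. If we formally move $B_j$ to the right using (4.7), then (4.4) turns the LHS of (S) into
$$\Big\langle B_i(u_1)B_i(u_2)B_j(v),\,-\frac{s(u_1-u_2-1)F}{s_1^-s_2^-}\Big\rangle.\tag{4.8}$$

Suppose that $(j,v)$ is alone in its part. Then the move is legitimate. Applying (Q) and then (H) to (4.8) gives $-R(F)$.

Otherwise, we may assume that $(i,u_1)$ is alone. Then $u_1+u_2\ne0$, so $R(F)=0$. Moving this mode to the left turns the LHS into
$$\langle B_i(u_1)B_i(u_2)B_j(v),K\rangle+\langle B_i(u_1)B_j(v)B_i(u_2),K'\rangle$$
for holomorphic germs $K,K'$. Comparison with (4.8) shows that $K+K's_2^+/s_2^-$ is a multiple of
$$s(u_1-u_2-1)+s(u_2-u_1-1)\,r_{ii}(u_2-u_1)=0.$$
Hence $(K,K')$ is a holomorphic multiple of $(s_2^+,-s_2^-)$, and the LHS vanishes by (Q). ∎

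### 4.4. Proof of Theorem 3.1

Apply Proposition 4.6 with $X'=I\times\Omega$ and $X''=I\times(\frac\tau2+\frac14\mathbb Z)$. Each fixed point of $E$ occurs in only one part, so the two structures commute.

Twist the second structure by the automorphism
$$A_i(z)\mapsto(\sqrt{-1})^{\mu''_i}A_i(-z),\qquad\Theta_i(z)\mapsto(-1)^{\mu_i''}\Theta_i(-z),$$
which moves its support to $\frac14\mathbb Z$. Then apply Proposition 4.5 to each structure. Each is modified only by its own operators, so they still commute. The statement about eigenvalues follows from (4.1). ∎

## 5. Proof: part II – simple modules

We first find which shifts can occur. Crossed modules are then obtained from straight ones by exchanging two components. Finally, we compare supports with highest weights.

### 5.1. Auxiliary results

In this subsection, $s(x)=x$.

**Lemma 5.1.** *Let $I\times\mathbb C=X'\sqcup X''$ with both parts saturated. Up to changes of sign, simple modules are in bijection with pairs of simple modules supported on $X'$ and $X''$. Under this bijection, shifts add and weights multiply.*

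*Proof.* By Lemma 4.3, a change of sign amounts to a twist at the fixed modes. Let $C'$ and $C''$ be the finite groups of such twists in $X'$ and $X''$.

Take a simple separated pair $V$, and a simple submodule $V'$ for the first structure. The sum of all submodules isomorphic to twists of $V'$ is stable under the second structure, so it equals $V$. Similarly, $V$ is a sum of twists of a simple module $V''$ for the second structure.

Conversely, fix $V'$ and $V''$. Let $\mathcal A'$ be the algebra by which the first structure acts on the direct sum of all $C'$-twists of $V'$. It is semisimple, and $C'$ permutes its simple factors transitively. Define $\mathcal A''$ likewise. The separated pairs in question are the modules over the nonzero algebra $\mathcal A$, obtained from $\mathcal A'\otimes\mathcal A''$ by inserting the anticommutation signs.

A $(C'\times C'')$-stable ideal of $\mathcal A$ is spanned by eigenvectors of the group. On eigenvectors, the two multiplications differ only by signs. Such an ideal is therefore also a stable ideal of the ordinary tensor product, and so it is zero or everything. Hence $\mathcal A$ is semisimple, and its simple modules form a single orbit. ∎

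**Lemma 5.2.** *Let $V$ be a nonzero $\mathbf Y_\mu$-module supported on a saturated set $X$.*

1. *We have $\mu_i\ge-1$ for all $i$.*
2. *If $\mu_i=-1$, then $(i,0)\in X$.*
3. *If $\mu_i=-1$ and $j\sim i$, then $\mu_j\ge1$.*

*Proof.* Taking $Z_j(u)=\sqrt{-1}\,u$ in (4.3) raises $\mu_j$ by one and leaves the other vertices unchanged. Write $b_r=b_{i,r}$.

(1) If $\mu_i\le-2$, we may assume $\mu_i=-2$. Then (2.5) gives
$$[b_1,b_0]=b_0^2,\qquad[b_2,b_0]=\{b_1,b_0\},\qquad[b_3,b_0]-[b_2,b_1]=\{b_2,b_0\}-2.$$
The first relation implies $\operatorname{tr}b_0^k=0$ for $k\ge2$, so $b_0$ is nilpotent. Let $\mathcal B$ be the algebra generated by $b_0,b_1,b_2$. The first two relations give $b_0\mathcal B\subset\mathcal Bb_0$, so $b_2b_0$ is nilpotent. But the third gives $\operatorname{tr}b_2b_0=\dim V$, a contradiction.

(2) Restrict to the graph with the single vertex $i$. It has a one-dimensional module of shift $-1$, given by
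$$\langle B_i,f\rangle=f(0),\qquad\psi_i=u^{-2}.$$
This is the rational form of the fixed-point term in the GKLO formulae. If $(i,0)\notin X$, then Lemma 5.1 combines it with a simple submodule of $V$ into a module of shift $-2$. This contradicts (1).

(3) Otherwise, we may assume $\mu_j=0$. By (2.5), $[b_1,b_0]=b_0^2-1$. Taking traces shows that $b_0$ is not nilpotent.

On the other hand, put $y=b_{j,0}$. Relation (S) with $F=1$ gives $[b_0,[b_0,y]]=0$ and $[y,[y,b_0]]=-b_0$. Thus $b_0$, $y$ and $[b_0,y]$ span a solvable Lie algebra whose derived algebra contains $b_0$. By Lie's theorem $b_0$ is nilpotent, a contradiction. ∎

### 5.2. Proof of Theorem 3.2

Part (2) is immediate from Theorem 3.1.

Choose a bipartite colouring $\varepsilon\colon I\to\{0,1\}$, and put $e=((-1)^{\varepsilon(i)})_{i\in I}$. The sets
$$X_c=\{(i,u):u\in\tfrac12(\varepsilon(i)+c)+\mathbb Z\}\qquad(c=0,1)$$
are saturated, as is the complement $X_2$ of their union. The fixed mode $(i,0)$ lies in $X_{\varepsilon(i)}$.

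Let $V_+$ and $V_-$ be simple modules with opposite shifts. By Lemma 5.1, each has three components, and the six shifts sum to zero. Let $t_i$ be the number of these shifts whose $i$-th entry is $-1$. For $j\sim i$, summing the $j$-th entries and using Lemma 5.2 gives $0\ge t_i-t_j$.

By symmetry, equality holds. So in each of the six shifts, the $j$-th entry is $1$ if the $i$-th entry is $-1$, and lies in $\{0,-1\}$ otherwise. As $\Gamma$ is connected, each shift is $0$ or $\pm e$. By Lemma 5.2(2), the components of $V_\pm$ on $X_0,X_1,X_2$ have shifts
$$-\theta^0_\pm e,\qquad\theta^1_\pm e,\qquad0,$$
where $\theta_\pm^c\in\{0,1\}$ and
$$\theta^0_++\theta^0_-=\theta^1_++\theta^1_-.\tag{5.1}$$

Take $V_+=L$, and let $V_-$ be the trivial module. Then (5.1) gives $\theta_+^0=\theta^1_+$, which proves (1).

In general, the shifts of $V_\pm$ are nonzero exactly when $\theta^0_+\ne\theta^1_+$. By (5.1), this means
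$$\theta_+^0=\theta_-^1\ne\theta_-^0=\theta_+^1.$$
Exchange the $X_1$-components of $V_+$ and $V_-$, using Lemma 5.1. The result is a pair of simple $\mathbf Y_0$-modules with different values of $\theta$. The support conditions are preserved, since $\frac12\mathbb Z$ lies in both $\Omega$ and $\frac14\mathbb Z$. The same exchange turns any such pair into a crossed one, and it is its own inverse. This proves (3). ∎

### 5.3. Supports and highest weights

Let $S(u)$ be the generating matrix of $Y(\mathfrak o_N)$ in an orthonormal basis. We use three known facts.

**(T1)** [LWZ23]. Let $d_k(u)$ be the diagonal entries in the Gauss decomposition of $S(u)$, and $f_k(u)$ the subdiagonal entries of the lower triangular factor. Then $\mathbf Y_0$ is embedded by
$$\psi_k(u)=d_k(u-\tfrac k2)^{-1}d_{k+1}(u-\tfrac k2),\qquad\sum_{r\ge0}b_{k,r}u^{-r-1}=f_k(u-\tfrac k2).$$
The $d_k$ commute. The series $d_1=S_{11}$ is even, and satisfies (H) as if it belonged to an extra vertex adjacent only to $1$.

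**(T2)** [Mol07, Ch. 2]. Simple $\mathbf Y_0$-modules are the restrictions of simple $Y(\mathfrak o_N)$-modules, taken up to multiplication of $S(u)$ by an even scalar series. The product
$$Q_k(u)=d_1(u)d_2(u-1)\cdots d_k(u-k+1)$$
is the Sklyanin determinant of the upper left $k\times k$ block. In particular, it is a polynomial in the entries of $S(u),\dots,S(u-k+1)$, with rational coefficients whose poles lie in $\frac12\mathbb Z$.

**(T3)** [Mol07, §§2.5, 4.2]. The simple module of highest weight $\nu$ is a subquotient of the restriction, along $S(u)=T(u)T^t(-u)$, of a possibly infinite-dimensional simple $Y(\mathfrak{gl}_N)$-module. The latter has highest weight $(1,\dots,1,\nu_0^{1/2},\nu_1,\dots,\nu_n)$, where $\nu_0$ is omitted for even $N$. Since $Q_N(u)=\operatorname{qdet}T(u)\operatorname{qdet}T(-u+N-1)$, the series $Q_N(u)$ acts by
$$\nu_0(u-n)\prod_{k=1}^n\nu_k(u-N+n-k+1)\,\nu_k(-u+n-k).\tag{5.2}$$

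**Lemma 5.3.** *Let $\Sigma\subset\mathbb C$ contain $0$ and be stable under $u\mapsto-u$ and $u\mapsto u+\frac12$. Then $L=L(P,\theta)$ is supported on $\Sigma$ if and only if all roots of the $P_k$ lie in $\Sigma$.*

*Proof.* Call a rational function *regular* if it has no poles outside $\Sigma$.

Suppose that $L$ is supported on $\Sigma$. Choose a common eigenvector of the $d_k$, and normalize $S(u)$ so that $d_1$ acts on it by $1$. Its images under products of the $b_{k,r}$ span $L$, so (H) shows that $d_1^{\pm1}$ are regular. By (T1), all $d_k^{\pm1}$ are regular, and so is $S_{21}=f_1d_1$.

The action of $\mathfrak o_N$ on $L$ integrates to $\mathrm{Spin}_N$. Under this group, every entry of $S(u)$ is conjugate to $S_{11}$ or $S_{21}$. Hence $S(u)$ and the $\nu_k$ are regular. As $Q_N^{-1}$ is regular, (5.2) shows that the $\nu_k$ have no zeros outside $\Sigma$. Thus $P_k(u+1)/P_k(u)$ has no zeros or poles outside $\Sigma$, and the roots of $P_k$ lie in $\Sigma$.

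Conversely, suppose that the roots lie in $\Sigma$. By (3.1), we can normalize $S(u)$ so that all $\nu_k^{\pm1}$ are regular, with $\nu_0=1$ for odd $N$. After clearing denominators, the highest weight in (T3) is polynomial in $u^{-1}$. The corresponding $Y(\mathfrak{gl}_N)$-module is a subquotient of a tensor product of evaluation modules, on which $T(u)$ is polynomial in $u^{-1}$. Therefore $S(u)$ and all $Q_k$ are regular on $L$. By (5.2), so is $Q_N^{-1}$.

Fix $c\notin\Sigma$ and a joint eigenvalue of the $d_k$. Let $o_k\ge0$ count the zeros in $c+\mathbb Z$ of the corresponding eigenvalue of $Q_k$. Then $o_0=o_N=0$. By (T1), the component of $L$ on the saturated set
$$\{(k,u):u\in\pm c+\tfrac k2+\mathbb Z\}$$
has shift $(o_{k+1}-2o_k+o_{k-1})_k$. This set contains no fixed modes, so the sequence $(o_k)$ is convex by Lemma 5.2. It follows that all $o_k$ vanish. Hence no weight of $L$ has a zero or pole outside $\Sigma$.

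A nonzero $B(j,v)$ with $v\notin\Sigma$ would change the order of a weight at $(j,v+1)$. So the $B_j$ are supported on $\Sigma$. By (Q), the $\psi_j$ are then regular. They are invertible outside $\Sigma$, so the $D_j$ are supported on $\Sigma$ as well. ∎

**Lemma 5.4.** *We have $\theta(L(P,\theta))=\theta$.*

*Proof.* The coefficient of $u^{-1}$ in (3.1) shows that $\theta=1$ exactly when the $\mathfrak o_N$-weights of $L$ are half-odd integers. Both this property and $\theta(L)$ pass to simple submodules over the subalgebra attached to the vertices $1,2$. We may therefore assume $N=3$.

Normalize $\nu_0=1$, and let $o(\cdot)$ denote the total order on $\frac12+\mathbb Z$. By (3.1) and (5.2), $o(Q_3)=2o(\nu_1)=-2\theta$.

The series $\nu_0$ is an eigenvalue of the diagonal entry of $S(u)$ attached to a unit vector, and this entry is conjugate to $d_1$. So there is a joint eigenvalue with $d_1=1$. For it, (T1) and Theorem 3.2(1) give $o(d_2)=-2\theta(L)$ and $o(d_3)=0$. Hence $o(Q_3)=-2\theta(L)$. ∎

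### 5.4. Proof of Theorem 3.3

By Molev's classification and Lemma 5.3, the pairs $(L(P^+,\theta_+),L(P^-,\theta_-))$ with $\mathbf P\in\mathcal P$ lie in $\operatorname{Irr}(\Omega)\times\operatorname{Irr}(\frac14\mathbb Z)$ and exhaust this set up to changes of sign. By Lemma 5.4, the condition in Theorem 3.2(3) is $\theta_+\ne\theta_-$. Theorem 3.2 now gives every assertion except the last.

For odd $N$, each change of sign is conjugation by a diagonal matrix in $SO_N$. It therefore preserves the isomorphism class of $L(P,\theta)$, which determines $P$ and $\theta$. ∎
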